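\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{defi}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\sT}{\mathsf T}
\newcommand{\sK}{\mathsf K}
\newcommand{\sC}{\mathsf C}
\newcommand{\sG}{\mathsf G}
\newcommand{\sU}{\mathsf U}
\newcommand{\sV}{\mathsf V}
\newcommand{\sI}{\mathscr I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\dd}{\mathfrak d}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\eps}{\varepsilon}
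\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The Boltzmann equation with harmonic potential]{On the Boltzmann equation with harmonic potential: runaway halos and nonlinear instability of time-periodic Maxwell--Boltzmann distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the hard-sphere Boltzmann equation in an isotropic harmonic trap, for data that need not have the Gaussian tail of the equilibrium. We prove the following.
(i) Every time-periodic Maxwell--Boltzmann distribution, the static one included, is nonlinearly unstable. Each of its neighbourhoods in the Schwartz class contains a datum with the same thirteen conserved quantities whose solution is global and has sixth moment tending to infinity.
(ii) These solutions split into a Maxwellian core and a Maxwellian halo whose mass vanishes and whose temperature diverges. Their distance to equilibrium in $L^1$ with a weight of degree $k\ge2$ is $t^{(k-k_*)/(k_*+4)+o(1)}$, where $k_*$ is explicit and equals $5.07\ldots$ in the static case.
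(iii) Near a non-rotating equilibrium, this behaviour holds on a relatively open set of reflection-symmetric data with polynomial tails.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In his memoir of 1876 \cite{Bo}, Boltzmann used the $H$-theorem to predict the fate of a gas held by an external force. He found that the harmonic force is exceptional, because it allows Maxwellian states that oscillate for ever. We study the approach to these states for a gas of hard spheres:
\begin{equation}\label{BE}
\sT F=Q(F,F),\qquad F|_{t=0}=F_0,\qquad \sT:=\partial_t+v\cdot\nabla_x-x\cdot\nabla_v .
\end{equation}

\noindent$\bullet$ The unknown $F(t,z)\ge0$ is the density of particles at $z=(x,v)\in\R^3\times\R^3$.

\noindent$\bullet$ The collision operator is $Q(f,g)=Q^+(f,g)-\nu(f)g$, where
\[
Q^+(f,g)=\frac1{4\pi}\int_{\R^3\times\mathbb S^2}|v-v_*|f(v')g(v_*')\,d\mathbf e\,dv_*,\qquad
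\nu(f)=\int_{\R^3}|v-v_*|f(v_*)\,dv_*,
\]
and $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\mathbf e$. The operator $Q^+$ is symmetric in $f$ and $g$.

\noindent$\bullet$ The characteristics of $\sT$ are called \emph{orbits}. Along them $(X,V):=(x\cos t-v\sin t,\ x\sin t+v\cos t)$ is constant. A function or set defined in terms of $(X,V)$ alone is called \emph{invariant}.

\subsection{The approach to equilibrium in a harmonic trap}
Let $\sI$ be the thirteen-dimensional space spanned by $1$, $|X|^2$, $X\cdot V$, $|V|^2$ and the components of $X$, $V$, $X\times V$. Equation \eqref{BE} conserves $\int F\varphi\,dz$ for $\varphi\in\sI$. We write $\Psi(F)$ for the vector of these thirteen quantities.

\begin{defi}
A time-periodic Maxwell--Boltzmann distribution, or Maxwellian for short, is a positive function $M(t,z)$, integrable in $z$, with $\log M\in\sI$. It is centred if $\log M$ has no linear term, and non-rotating if $\log M$ has no term in $X\times V$.
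\end{defi}

Cao, He and Ji \cite{CHJ} proved that these are exactly the non-zero solutions of constant entropy, and that every non-zero datum of finite mass and energy shares its thirteen conserved quantities with exactly one of them. The solution is expected to converge to that Maxwellian. The known nonlinear stability theorems require the perturbation to decay at a Gaussian rate close to that of $M$, and \cite[Section 1.4]{CHJ} raises the problem of weakening this requirement. We address two questions.

\smallskip
\noindent\underline{$(Q1)$. Stability without Gaussian tails.} If $F_0$ is close to $M(0)$ in a polynomially weighted space, or even in the Schwartz class, does $F$ stay close to $M$ in weighted norms? Do its moments at least stay bounded?

\smallskip
\noindent\underline{$(Q2)$. Global dynamics.} What becomes of the far tail of such a solution, and how fast does the gas relax?

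\smallskip
Both parts of $(Q1)$ have a negative answer, for every $M$. The tail can organize itself into a second Maxwellian which becomes hotter and hotter, and which sets the rate of relaxation.

\subsection{Short review and difficulties}

\noindent$\bullet$ Without a potential, the tails of a hard-sphere gas are well behaved in the cases that are understood. Moments of homogeneous solutions are bounded uniformly in time \cite{El}. On the torus, Maxwellians are exponentially stable in polynomially weighted spaces \cite{GMM}. For large data in a bounded domain, Desvillettes and Villani \cite{DV} obtain convergence faster than any power of $t$, assuming a lower bound and uniform bounds on all moments and derivatives.

\noindent$\bullet$ With a potential, linearized equations are studied in \cite{Ta,CDH,HJL} and the BGK model in \cite{BC}. Nonlinear stability of time-periodic Maxwellians was proved in \cite{CHJ} for the Landau equation. He and Ji \cite{HJ} recently proved it for cutoff Boltzmann equations, including \eqref{BE}. They assume that $M^{-a}(F_0-M)$ is small in $L^\infty$ for a suitable $a\in(\frac34,1)$, and obtain decay faster than $t^{-1/2}$. To our knowledge, neither global strong solutions of \eqref{BE} with polynomial tails nor solutions with unbounded moments have been constructed before.

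\noindent$\bullet$ The mechanism we use has relatives in physics. The set of orbits that meet a small central absorber is the \emph{loss cone} of stellar dynamics \cite{FR,LS}. Dilute hot clouds around a trapped cold gas are discussed in \cite{CEW}.

\smallskip
There are three difficulties. First, a particle on a large circular orbit almost never meets the bulk of the gas. The tail collides with itself far more often, so it cannot be treated by linearizing at $M$. Second, the solution has two scales whose ratio tends to infinity, and both must be controlled for all time. Third, a fast particle that does hit the bulk starts an avalanche through all intermediate energies, and the avalanche must not disturb the outer scale.

\subsection{Notations and main results}

\subsubsection{Notations}
We write $\lr z=(1+|z|^2)^{1/2}$. The symbols $\ls$ and $\sim$ denote bounds up to constants, and subscripts record dependence on parameters. The \emph{periods} are the intervals $I_l=[l\pi,(l+1)\pi)$. For a function $g(t,z)$ we put
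\[
[g]:=\int_{I_l}g(s,z(s))\,ds ,
\]
where $I_l$ is the current period and $z(s)$ is the orbit through the point considered. Invariant factors can be taken out of this bracket.

Let $X_n$ be the space of continuous functions with finite norm $\sup\lr z^n|F|$. A \emph{solution of class $X_n$} is a continuous function $F\ge0$ that is bounded in $X_n$ on bounded time intervals and satisfies \eqref{BE} along every orbit.

\subsubsection{The critical exponent}
Put
\begin{equation}\label{consts}
\mu=\frac{2\sqrt2}{\sqrt2+\log(1+\sqrt2)},\qquad
c_2=\mu+\tfrac12,\quad d_2=\mu-\tfrac12,\quad c_4=\tfrac92\mu+\tfrac34,\quad d_4=\tfrac72\mu-\tfrac34 .
\end{equation}
The temperature of a Maxwellian $M$ depends on $t$ only. Let $\chi\ge1$ be the ratio of its maximum to its minimum. Define $u\in[0,1)$, $\varsigma_*$ and $k_*=k_*(M)$ by
\begin{equation}\label{kstar}
\frac{(1+u)(c_4+d_4u)}{(1-u)(c_4-d_4u)}=\chi,\qquad
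\varsigma_*=-\frac{d_4u^2}{2c_4},\qquad
\frac2{k_*}=1-\frac{c_4+d_4\varsigma_*}{6(c_2+d_2\varsigma_*)} .
\end{equation}
The number $k_*$ decreases with $u$, and $4.7<k_*<5.1$. For the static Maxwellian,
\[
k_*=\frac{16\mu+8}{2\mu+3}=5.07\ldots
\]

\subsubsection{Main results}
The first theorem answers $(Q1)$.

\begin{thm}[Nonlinear instability]\label{T1}
Let $M$ be any time-periodic Maxwell--Boltzmann distribution. There is $n_0\ge13$ such that the following holds for each $n\ge n_0$. Every neighbourhood of $M(0)$ in the Schwartz class contains a positive $F_0$ with $\Psi(F_0)=\Psi(M)$ for which \eqref{BE} has a unique global solution of class $X_n$, and for $0\le k\le n-7$,
\begin{equation}\label{rate}
\int_{\R^6}\lr z^k|F(t)-M(t)|\,dz=t^{\frac{\max\{k,2\}-k_*}{k_*+4}+o(1)}\qquad\text{as }t\to\infty .
\end{equation}
In particular $F-M\to0$ in $L^1$, while every moment of order $k>k_*$ tends to infinity.
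\end{thm}

The next two theorems answer $(Q2)$ for these solutions and show that their behaviour is robust.

\begin{thm}[Core and halo]\label{T2}
For the solutions of Theorem \ref{T1} there are Maxwellians $M_c$ and $N$ with time-dependent parameters and the following properties. The parameters of $M_c$ converge to those of $M$. The Maxwellian $N$ has mass $m(t)$ and covariance comparable to $R(t)^2$ times the identity, where
\[
R(t)=t^{\frac1{k_*+4}+o(1)},\qquad m(t)=R(t)^{-k_*+o(1)} .
\]
For all $t\ge0$ and $0\le k\le n-7$,
\begin{equation}\label{profile}
\int_{\R^6}\lr z^k|F-M_c-N|\,dz\ls R^{-0.03}\,mR^k .
\end{equation}
\end{thm}

\begin{thm}[Openness]\label{T3}
Let $M$ be centred and non-rotating, and let $n\ge n_0$. Consider the non-negative $F_0\in X_n$ that satisfy $\Psi(F_0)=\Psi(M)$ and are unchanged by the three reflections $(x_i,v_i)\mapsto(-x_i,-v_i)$. Among them there is a relatively open set, with $M(0)$ in its closure, on which the solution is global and satisfies \eqref{rate} and the conclusions of Theorem \ref{T2}.
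\end{thm}

We add some comments.

\smallskip
\noindent\underline{(1).} In the static case the sixth moment grows like $t^{0.102\ldots}$ and the $L^1$ distance decays like $t^{-0.338\ldots}$. These exponents do not depend on the mass or temperature of the gas, or on the size of the perturbation.

\noindent\underline{(2).} The stability theorem of \cite{HJ} therefore has no analogue in $L^1$ with weight $\lr z^k$, $k>k_*$, however smooth and small the perturbation is. This contrasts with the torus \cite{GMM}. The uniform moment bounds on which the method of \cite{DV} relies fail in every Schwartz neighbourhood of every equilibrium, and so does rapid convergence. There is no conflict with \cite{CHJ,HJ}, since our perturbations are not small in their Gaussian norms.

\noindent\underline{(3).} We treat hard spheres only and make no claim about the Landau equation. We do not describe all data near $M$, and we do not study the smoothness of the solutions.

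\noindent\underline{(4).} The proof shows that a small rotation of the halo is amplified. We remove it by symmetry or by tuning one parameter. By analogy with accretion discs \cite{LP}, one may ask whether a rotating halo can carry a fixed amount of angular momentum and energy to infinity. We leave this open.

\subsection{Ideas and strategies}
This subsection is heuristic and is not used in the proofs.

\subsubsection{Why the halo heats up}
Surround a core of size one by a Maxwellian halo $N$ of mass $m\ll1$ and size $R\gg1$. A halo particle meets other halo particles at the rate $\lambda=mR^{-2}$. If its orbit passes at distance $p$ from the origin, it meets core particles at the rate $e^{-p^2/2}$. The core therefore empties the loss cone $\{p<b\}$, where $e^{-b^2/2}=\lambda$, and hardly affects the other orbits. The loss cone is a fraction $b^2/R^2$ of the halo, so the halo has time to remain Maxwellian.

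Collisions within the halo refill the loss cone at the rate $\nu(N)N$. In the static case, the particles lost in this way have mean energy about $1.82R^2$, whereas the mean energy in the halo is $3R^2$. Hence the halo gets hotter as it loses mass, with $m\approx R^{-k_*}$. Its $k$-th moment $mR^k$ grows exactly when $k>k_*$.

\subsubsection{The barrier}
We bound the error pointwise by explicit invariant functions, and compare gain and loss over one period of each orbit. The collision frequency averaged along orbits is also the basic quantity in \cite{HJ}. The fact that the gain term is small relative to the loss term for steep polynomial weights goes back to \cite{Ca,Ar,GMM}. Two further observations are needed here. A collision at the edge of the loss cone almost always sends both particles deeper into it, and this confines the avalanche. The expansion of the halo acts as a damping on its own far tail, and this allows polynomial decay.

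\subsubsection{Local relaxation}
The comparison fails on two bounded regions, one at the scale of the core and one at the scale of the halo. There we use the linearized $H$-theorem, in a form that is uniform as the collision rate tends to zero. It is a compactness version of the $L^2$--$L^\infty$ method \cite{Guo} and of the coercivity over one period proved in \cite{HJ}.

\subsection{Organization of the paper}
Section \ref{S2} contains estimates for orbits and for the collision operator. Section \ref{S3} proves local relaxation. Section \ref{S4} studies the finite-dimensional system for the halo. Section \ref{S5} contains the a priori estimates, and Section \ref{S6} proves the theorems. The Appendix gives the local theory and two integrals.

\section{Orbits and the collision operator}\label{S2}

A \emph{form} is a positive definite quadratic element
\[
q=\mathsf a|X|^2+2\mathsf bX\cdot V+\mathsf c|V|^2+2X\cdot\mathsf RV
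\]
of $\sI$, where $\mathsf R$ is skew-symmetric. In this section $q$ ranges over a compact set of forms, on which the constants may depend, and $\cM=e^{-q/2}$. Put $e_t=(\cos t,\sin t)$. Completing the square as in \cite[Section 1.5]{CHJ} gives
\[
q=|x_q|^2+|v_q|^2,\qquad x_q=\beta^{-1/2}\mathsf Sx,\qquad v_q=\beta^{1/2}(v-\mathsf A(t)x),
\]
where $\mathsf A$ is a $\pi$-periodic matrix and
\[
\beta(t)=e_t\cdot\sC e_t,\qquad \sC=\begin{pmatrix}\mathsf c&-\mathsf b\\-\mathsf b&\mathsf a\end{pmatrix},\qquad
\mathsf S=\big((\det\sC)\,\mathbb I+\mathsf R^2\big)^{1/2}.
\]
The temperature of $\cM$ is $1/\beta$.

Define $\tau(t)$ by $e_\tau=\beta^{-1/2}\sC^{1/2}e_t$, so that $d\tau/dt=\sqrt{\det\sC}/\beta\sim1$. Then $x_q=Ye_\tau$, where $Y=\mathsf S\,(X\ V)\,\sC^{-1/2}$ is an invariant $3\times2$ matrix. Let $p\le p_+$ be its singular values and put $d^2=p_+^2-p^2$. Along an orbit,
\begin{equation}\label{ellipse}
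|x_q|^2=p^2+d^2\sin^2(\tau-\tau_0),\qquad p_+\sim|z| .
\end{equation}
We call $p$ the \emph{pericentre}. Finally put
\[
w:=\frac{dx_q}{d\tau}=\Big(\frac{\beta}{\det\sC}\Big)^{1/2}\mathsf S\Big(v-\frac{\beta'}{2\beta}x\Big).
\]

\begin{lem}\label{orbit}
\begin{enumerate}
\item[(i)] For $\kappa>0$ we have $[e^{-\kappa|x_q|^2}]\sim_\kappa\lr d^{-1}e^{-\kappa p^2}$. Also $\lr d\ls\lr z\ls\lr p\lr d$ and $[\lr x^{-4/3}]\ls\lr z^{-1}$.
\item[(ii)] There is $c_0\in(0,\frac12]$ with $p^2\le(1-c_0)q$. For $j=\pm1$,
\[
\big[\lr{v_q}^je^{-|x_q|^2/2}\big]\sim\lr z^j\lr d^{-1}e^{-p^2/2}.
\]
In particular $[\nu(\cM)]\sim\lr z\lr d^{-1}e^{-p^2/2}$, and $e^{-p^2/2}\ls[\nu(\cM)]\ls1$.
\item[(iii)] $(|x_q|^2-p^2)(|w|^2-p^2)=(x_q\cdot w)^2$ and $|x\times v|\ls p|z|$.
\item[(iv)] The set $\{|z|\le\Lambda,\ s_1\le p^2\le s_2\}$ has volume $\ls(s_2-s_1)\Lambda^4$. There is a finite positive measure $\varpi\neq0$ on $\mathbb S^2$ such that, for continuous and rapidly decreasing $\psi$,
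\[
\lim_{\eps\to0}\frac1{\eps^{2}}\int_{p\le\eps}\psi(X,V)\,dXdV
=\int_{\mathbb S^2}\int_{\R^2}\psi(\zeta_1\mathbf e,\zeta_2\mathbf e)\,(\zeta\cdot\sC^{-1}\zeta)\,d\zeta\,d\varpi(\mathbf e).
\]
The limit is uniform on equicontinuous families with uniform decay.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from \eqref{ellipse}, which in particular gives $|x_q|\ge p_+|\sin(\tau-\tau_0)|$.

For (ii), note that $q-p^2$ is the maximum of $|v_q|^2$ on the orbit. If it vanishes, then $\nabla_vq=0$ along the orbit. Since $\sT\nabla_vq=-\nabla_xq$, this forces $z=0$. Homogeneity and compactness now give $c_0$. At the times when $|v_q|^2\le c_0q/2$ we have $|x_q|^2\ge p^2+c_0q/2$, so by (i) these times are negligible for large $|z|$. At all other times $\lr{v_q}\sim\lr z$. The last assertion holds because $\nu(\cM)\sim\lr{v_q}e^{-|x_q|^2/2}$.

The matrix $(x_q\ w)$ is $Y$ times a rotation. So its Gram matrix has eigenvalues $p^2$ and $p_+^2$, and $|x_q\times w|=pp_+$. This gives (iii).

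In singular value coordinates, $dY$ is a constant times $(p_+^2-p^2)\,d(p_+^2)\,d(p^2)$ times the invariant measure on the singular frames. This gives the volume bound. It also gives the limit measure $c|\xi|^2d\xi\,d\mathbf e$ on the matrices $Y=\mathbf e\otimes\xi$. Substituting $\zeta=|\mathsf S^{-1}\mathbf e|\,\sC^{1/2}\xi$ yields (iv).
\end{proof}

We use Carleman's representation \cite{Ca},
\begin{equation}\label{carleman}
Q^+(f,g)(v)=\frac1\pi\int_{\R^3}\frac{f(v')}{|v-v'|}\int_{\Sigma}g(v_*')\,dv_*'\,dv',
\end{equation}
where $\Sigma$ is the plane through $v$ orthogonal to $v-v'$. We write $\cP f(v)=\int f(v')|v-v'|^{-1}dv'$. A prime on a function means evaluation at $z'=(x,v')$. Let $Q^+_<$ be the part of \eqref{carleman} where $|v'_q|\le|(v'_*)_q|$. Then $Q^+(f,g)=Q_<^+(f,g)+Q_<^+(g,f)$. Put $r=(1+q)^{1/2}$ and $\omega_n=r^{-n}$.

\begin{lem}\label{gain}
Let $f\ge0$, $\omega=\omega(r)\ge0$, $\Omega(r)=\int_r^\infty s\,\omega(s)\,ds$ and $n\ge7$. Then
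\begin{equation}\label{g1}
Q^+(f,\omega)\le\frac2\beta\int\frac{f(v')}{|v-v'|}\,\Omega(\underline r)\,dv',\qquad \underline r^2:=\max\{1,\ r^2-|v_q'|^2\}.
\end{equation}
If $r^{2.05}\omega$ is non-increasing and $r^n\omega$ is non-decreasing, then $\Omega(\underline r)\le(r/\underline r)^n\Omega(r)$ and
\begin{equation}\label{g2}
Q^+(f,\omega)\ls_n\lr z\,\omega\int f(v')\lr{z'}^{n+1}\big(1+|v-v'|^{-1}\big)\,dv' .
\end{equation}
Finally, with $C$ independent of $n$,
\begin{equation}\label{g3}
Q_<^+(\omega_7,\omega_n)\le\Big(\frac Cn\lr z\lr x^{-4}+C_n\lr z^{-3}\Big)\omega_n,
\qquad Q^+(\omega_n,\omega_n)\ls_n\lr z\lr x^{-4}\omega_n .
\end{equation}
\end{lem}

\begin{proof}
By conservation of momentum and energy, $|(v'_*)_q|^2\ge|v_q|^2-|v'_q|^2$. So $r(x,v_*')\ge\underline r$ on $\Sigma$. In polar coordinates, the integral of $\omega$ over the part of a plane where $r\ge\underline r$ is at most $2\pi\Omega(\underline r)/\beta$. This proves \eqref{g1}.

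Under the monotonicity assumptions, $r^{n-2}\Omega$ is non-decreasing and $\Omega\le20r^2\omega$. Moreover $r/\underline r\le\lr{v'_q}$ and $\lr z\le\lr{z'}+|v-v'|$. This gives \eqref{g2}.

For $Q_<^+$ we also have $r(x,v_*')\ge r/\sqrt2$. Take $\omega=\omega_n$. Where $|v_q'|^2\le r^2/n$, we use $\Omega(\underline r)\le Cr^2\omega_n/n$ and $\cP\omega_7\ls\lr x^{-4}\lr z^{-1}$. On the rest, we use $\Omega(r/\sqrt2)\ls_nr^2\omega_n$ and $\cP(\omega_7\one_{|v'_q|^2>r^2/n})\ls_nr^{-5}$. This proves the first bound in \eqref{g3}, and the second follows from it.
\end{proof}

The linearized collision operator at $\cM$ is $L=\sK-\nu(\cM)$, where $\sK g=2Q^+(\cM,g)-\nu(g)\cM$. If $|g|\le\omega$, then $|\sK g|\le\mathcal K\omega:=2Q^+(\cM,\omega)+\nu(\omega)\cM$.

\begin{lem}\label{ratio}
For $0<\theta<1$ and $n\ge7$, with $C$ independent of $n$,
\[
[\mathcal K\cM^\theta]\le\frac{C_\theta}{\lr z}\,[\nu(\cM)]\,\cM^\theta,\qquad
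[\mathcal K\omega_n]\le\Big(\frac Cn+\frac{C_n}{\lr z}\Big)[\nu(\cM)]\,\omega_n .
\]
\end{lem}

\begin{proof}
For $\omega=\cM^\theta$ we have $\Omega(\underline r)\ls_\theta e^{\theta|v_q'|^2/2}\omega$. Hence $\mathcal K\omega\ls_\theta e^{-|x_q|^2/2}\omega$. For $\omega_n$, splitting \eqref{g1} at $|v_q'|^2=r^2/n$ gives
\[
Q^+(\cM,\omega_n)\le\Big(\frac Cn\,\frac{\lr z^2}{\lr{v_q}}+C_n\Big)e^{-|x_q|^2/2}\omega_n .
\]
Also $\nu(\omega_n)\cM\ls\lr ze^{-q/2}\ls\lr ze^{-c_0q/2}[\nu(\cM)]$. Now apply Lemma \ref{orbit}(i) and (ii).
\end{proof}

\section{Local relaxation for the linearized equation}\label{S3}

Here $\cM=ce^{-q/2}$ is a fixed centred Maxwellian, $\nu=\nu(\cM)$, and $L=\sK-\nu$ is the linearized operator at $\cM$.

\begin{prop}\label{relax}
There is $n_1$, locally uniform in $\cM$, such that the following holds for $n\ge n_1$. Let $\epsilon_j\in(0,1]$ and $\epsilon_j(t_j-s_j)\to\infty$. Let $\cO_j$ be invariant sets such that the volume of $\{|z|\le\Lambda\}\setminus\cO_j$ tends to zero for each $\Lambda$. Suppose that, for $t\in[s_j,t_j]$, the functions $u_j$ vanish outside $\cO_j$ and satisfy
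\[
|u_j|\le C\omega_n,\qquad \sT u_j=\epsilon_j(Lu_j+S_j)\quad\text{in }\cO_j .
\]
Suppose also that, uniformly in time, $\Psi(u_j)\to0$, and $[|S_j|]\to0$ uniformly on $\cO_j\cap\{|z|\le\Lambda\}$ for each $\Lambda$. Then $u_j(t_j)\to0$ uniformly on bounded sets.
\end{prop}

\begin{proof}
In this proof, ``locally'' means uniformly on each set $D_\Lambda=\{\epsilon_j(t_j-t)\le\Lambda,\ |z|\le\Lambda\}$. For fixed $\Lambda$ and $\Lambda'$, Duhamel's formula along orbits gives on $D_\Lambda$
\begin{equation}\label{duh}
|u_j|\le\epsilon_j\int_{t-\Lambda'/\epsilon_j}^te^{-\epsilon_j\int_s^t\nu}\,|\sK u_j|\,ds+Ce^{-c_\Lambda\Lambda'}+o(1).
\end{equation}

\noindent\underline{Step 1: A Gaussian bound.}
Let $\omega$ be $\cM^{3/4}$ or $\omega_n$. The functions $\nu$ and $\mathcal K\omega$ are $\pi$-periodic along orbits, and $\epsilon_j[\nu]\ls1$. Summing a geometric series, we get
\[
\epsilon_j\int_{-\infty}^te^{-\epsilon_j\int_s^t\nu}\,\mathcal K\omega\,ds\le C\,\frac{[\mathcal K\omega]}{[\nu]} .
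\]
By Lemma \ref{ratio}, this is at most $\omega/2$ for $|z|\ge A$, if $n_1$ and then $A$ are large. Choose $C_0$ so that $|u_j|\le C_0\cM^{3/4}$ for $|z|\le A$.

Suppose that $|u_j|\le C_0\cM^{3/4}+\vartheta\omega_n+o(1)$ locally, as is true for $\vartheta=C$. The operator $\mathcal K$ maps sequences that are $O(\omega_n)$ and locally $o(1)$ to sequences that are locally $o(1)$. So \eqref{duh}, with $\Lambda'$ arbitrarily large, gives the same bound with $\vartheta/2$. Hence the bound holds with $\vartheta=0$.

\smallskip
\noindent\underline{Step 2: Decay in $L^2$.}
Intersect $\cO_j$ with a ball whose radius tends to infinity slowly, restrict $u_j$ to it, and increase $s_j$ while keeping $\epsilon_j(t_j-s_j)\to\infty$. By Step 1, a diagonal argument and dominated convergence, we can arrange that on all of $\R^6$
\[
|u_j|\le2C_0\cM^{3/4},\qquad \sT u_j=\epsilon_j(Lu_j+\tilde S_j),\qquad
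\delta_j:=\sup_l\int_{I_l}\!\int|\tilde S_j|\,\cM^{-1/4}\to0 .
\]
Increasing $s_j$ again, we may assume $\epsilon_j(t_j-s_j)\delta_j\to0$. Put $\|u\|^2=\int u^2/\cM$ and $\mathcal D(u)=-\int uLu/\cM\ge0$. Then
\begin{equation}\label{energy}
\frac12\frac d{dt}\|u_j\|^2+\epsilon_j\mathcal D(u_j)\le2C_0\,\epsilon_j\int|\tilde S_j|\,\cM^{-1/4}.
\end{equation}
So the first half of $[s_j,t_j]$ contains a period on which $\int\mathcal D(u_j)\,dt\to0$. Translate this period to $[0,\pi]$.

Let $\mathbb P$ be the projection, at fixed $(t,x)$, onto $\cM\,\mathrm{span}\{1,v,|v|^2\}$. The linearized hard-sphere operator has a spectral gap on the complement of this space \cite[Chapter 7]{CIP}. Together with the Gaussian bound, this gives $u_j-\mathbb Pu_j\to0$ and $Lu_j\to0$ in $L^1([0,\pi]\times\R^6)$. Thus $u_j$ differs by $o(1)$ in $L^1\cap L^2$ from the solution of $\sT u=0$ with the same value at $t=0$.

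For that solution, $(\partial_t+v\cdot\nabla_x)u=\nabla_v\cdot(xu)$ with $u$ and $xu$ bounded in $L^2$. By the averaging lemma \cite{DL}, its velocity averages are locally compact in $L^2$. Hence a subsequence of $u_j$ converges strongly to some $\cM\varphi$, where $\sT\varphi=0$ and $\varphi\in\mathrm{span}\{1,v,|v|^2\}$ at each $(t,x)$. Such a $\varphi$ belongs to $\sI$. For smooth $\varphi$ this is the computation in \cite[proof of Proposition 2.1]{CHJ}, and the general case follows by mollifying in $(X,V)$. Since $\Psi(\cM\varphi)=0$, we get $\varphi=0$. By \eqref{energy}, $\|u_j(t)\|\to0$ uniformly on the second half of $[s_j,t_j]$.

\smallskip
\noindent\underline{Step 3: Pointwise decay.}
By \eqref{carleman}, the function $k_j(t,x)=\sup_v|\sK u_j|$ is bounded and is $\ls(\int u_j^2/\cM\,dv)^{1/2}$. So $k_j\to0$ in $L^6_x$. For fixed $(t,x)$, the map from $v$ to the position $x(s)$ on the orbit has Jacobian $|\sin(t-s)|^3$. Therefore
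\[
\int_{|v|\le\Lambda}k_j(s,x(s))\,dv\le C_\Lambda|\sin(t-s)|^{-1/2}\|k_j(s)\|_{L^6}.
\]
Integrating \eqref{duh} in $v$, we find that $\int|u_j|\,dv\to0$ locally. By \eqref{carleman} and the Gaussian bound, $\sK u_j\to0$ locally. A last use of \eqref{duh} completes the proof.
\end{proof}

\section{The macroscopic quantities of the halo}\label{S4}

From now on $M$ is the Maxwellian of Theorem \ref{T1}. Equation \eqref{BE} is unchanged by rotations and by translation along an orbit. So we may assume that $M=ce^{-q/2}$ is centred and that its rotation axis, if any, is the third axis. The letters $q,p,d,w,\sC,c_0$ now refer to $M$.

A function is called \emph{symmetric} if it is unchanged by $z\mapsto-z$ and by $(x_3,v_3)\mapsto(-x_3,-v_3)$. Thus $M$ and $p$ are symmetric. The symmetric elements of $\sI$ are spanned by $1$, $|X|^2$, $X\cdot V$, $|V|^2$ and $(X\times V)_3$.

For a symmetric Maxwellian $N$, define its mass $m$, size $R$, shape $\sG$ and spin $\ell$ by
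\[
m=\int N,\qquad 3mR^2\,\sG=\int\begin{pmatrix}|X|^2&X\cdot V\\X\cdot V&|V|^2\end{pmatrix}N,\quad\det\sG=1,\qquad mR^2\ell=\int(X\times V)_3\,N .
\]
These determine $N$ by \cite[Theorem 1.2]{CHJ}. They do so smoothly, because the differential of $\log N\mapsto\Psi(N)$ is a Gram matrix. We write $q_N$ for the form of $N$, and $x_N$, $p_N$ for the associated normalized position and pericentre. Put
\begin{equation}\label{scales}
h=mR^{-6},\qquad\lambda=hR^4,\qquad b^2=2\log(1/\lambda),\qquad\gamma=\lambda b^2R^{-2},\qquad y=q_N^{1/2}.
\end{equation}
When $(\sG,\ell)$ stays in a compact set, so does the form $R^2q_N$. Then $N\sim he^{-y^2/2}$ and $y\sim|z|/R$, and Section \ref{S2} applies to $N$ in the variable $z/R$.

From now on, $o(1)$ denotes a quantity that tends to zero as $R\to\infty$, uniformly in everything except the fixed constants. The constants $C_M$ and $c_M$ depend on $M$ only. The letter $\varphi$ stands for $1$ or for one of the four quadratic functions above divided by $R^2$, so that $|\varphi|\ls\lr y^2$.

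We shall prove that in one period the halo $N$ is replaced by a halo $N'$ with
\begin{equation}\label{step}
\int(N'-N)\varphi\,dz=-\int_0^\pi\!\!\int_{p\le b}\nu(N)N\varphi\,dz\,dt+o(\gamma m).
\end{equation}
Here we study this recursion. We fix $J\ge6$, put $s=-\log m$, and write $\Delta$ for the increment from $N$ to $N'$.

\begin{prop}\label{ode}
There are a shape $\sG_*$, a compact neighbourhood $\mathcal V$ of $\sG_*$, and $\delta>0$, depending only on $M$, with the following properties. Call $N$ admissible if
\[
R^{-J}\le m\le R^{-4.5},\qquad\sG\in\mathcal V,\qquad|\ell|\le\delta .
\]
Let $N$ be admissible with $R$ large, and let $N'$ satisfy \eqref{step}.
\begin{enumerate}
\item[(i)] $p_N^2\le0.52\,q_N$.
\item[(ii)] $c_M\gamma\le\Delta s\le C_M\gamma$, $\ 4.5<\Delta s/\Delta\log R<6$ and $|\Delta\sG|+|\Delta\ell|\le C_M\gamma$. Moreover $\sG'\in\mathcal V$ and $q_{N'}\le(1-c_M\gamma)q_N$. In particular $N'$ is admissible unless $|\ell'|>\delta$.
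\item[(iii)] $\Delta\ell/\Delta s=c_N\ell+o(1)$ with $c_N\ge\frac12$.
\item[(iv)] Let $N_0,N_1,\dots$ be an infinite sequence of admissible Maxwellians linked by \eqref{step}. Then $\sG_l\to\sG_*$, $\ell_l\to0$, $m_l=R_l^{-k_*+o(1)}$ and $R_l=l^{1/(k_*+4)+o(1)}$.
\end{enumerate}
\end{prop}

\begin{proof}
\underline{Step 1: The flux.}
Rescale $z$ by $R$ and apply Lemma \ref{orbit}(iv) with $\eps=b/R$. Up to $o(\gamma m)$, the integral on the right of \eqref{step} becomes $\gamma m$ times an integral over the radial orbits $(X,V)=R(\zeta_1\mathbf e,\zeta_2\mathbf e)$. This integral depends smoothly on $(\sG,\ell)$. It is positive for $\varphi=1$. It vanishes for the angular momentum, because $X\times V=0$ on radial orbits.

We compute it for $\ell=0$. Put $\xi=\sG^{-1/2}\zeta$, $\beta_N=e_t\cdot\sG e_t$ and $\mathbf n=\beta_N^{-1/2}\sG^{1/2}e_t=e_\tau$. Then $dt=\beta_Nd\tau$ and $\beta_N^{-1}=\mathbf n\cdot\sG^{-1}\mathbf n$. Write $\xi=\xi_1\mathbf n+\xi_2\mathbf n^\perp$. The rescaled halo has spatial variance $\beta_N$ and temperature $\beta_N^{-1}$. So $\nu(N)N$ is proportional to $\beta_N^{-2}$ times
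\begin{equation}\label{law}
e^{-\xi_1^2-\xi_2^2/2}\,\nu_0(\xi_2),\qquad\nu_0(\xi_2):=\int_{\R^3}|\xi_2\mathbf e-v|\,e^{-|v|^2/2}dv .
\end{equation}
Let $\mathbb E$ be the expectation for which $(\xi_1,\xi_2)$ has density proportional to \eqref{law} and $\mathbf n$ is independent and uniform. Define symmetric traceless matrices $\sU$, $\sV$ by
\[
\sG\propto\mathbb I+\sU,\qquad\sG^{1/2}\sC^{-1}\sG^{1/2}\propto\mathbb I+\sV,
\]
and put $\varsigma=\frac14\tr(\sU\sV)\in(-\frac12,\frac12)$. Since $\sG^{-1}\propto\mathbb I-\sU$, the flux of $\varphi$ is proportional to
\[
\mathbb E\big\{(1-\mathbf n\cdot\sU\mathbf n)(|\xi|^2+\xi\cdot\sV\xi)\,\varphi\big\}.
\]
The direction $\hat\xi$ is uniform and independent of $(\xi_1,\xi_2)$. Averaging over the sign of $\xi_2$ at fixed $\hat\xi$ replaces $\mathbf n\cdot\sU\mathbf n$ by $|\xi|^{-2}(\xi_1^2-\xi_2^2)\,\hat\xi\cdot\sU\hat\xi$. By Lemma \ref{moments},
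\[
\mathbb E|\xi|^2=c_2,\qquad\mathbb E(\xi_2^2-\xi_1^2)=d_2,\qquad\mathbb E|\xi|^4=c_4,\qquad\mathbb E(\xi_2^4-\xi_1^4)=d_4 .
\]
So the mean of $\xi\otimes\xi$ over the lost particles is
\[
\Xi=\frac{\frac12(c_4+d_4\varsigma)\,\mathbb I+\frac14(c_4\sV+d_4\sU)}{c_2+d_2\varsigma}.
\]
To leading order, \eqref{step} says that $\Delta(3mR^2\sG)=R^2\sG^{1/2}\Xi\,\sG^{1/2}\Delta m$. Separating the size from the shape, we obtain
\begin{align}
\frac{\Delta\log R^2}{\Delta s}&=1-\frac{c_4+d_4\varsigma}{6(c_2+d_2\varsigma)}+O(|\ell|)+o(1),\label{odeR}\\
\frac{\Delta\sG}{\Delta s}&=-\frac{\sG^{1/2}(c_4\sV+d_4\sU)\,\sG^{1/2}}{12(c_2+d_2\varsigma)}+O(|\ell|)+o(1),\label{odeG}\\
\frac{\Delta\ell}{\Delta s}&=\Big(1-\frac{\Delta\log R^2}{\Delta s}\Big)\ell+o(1).\label{odeL}
\end{align}

\noindent\underline{Step 2: The limiting shape.}
Let $\mathcal L(\sG)=c_4\log\tr(\sC^{-1}\sG)+d_4\log\tr\sG$. Any two shapes are joined by a curve $a\mapsto\sG^{1/2}e^{a\mathsf D}\sG^{1/2}$ with $\mathsf D$ symmetric and traceless. Along such a curve $\mathcal L$ is strictly convex, and its derivative at $a=0$ is $\frac12\tr((c_4\sV+d_4\sU)\mathsf D)$. As $\mathcal L$ is proper, it has exactly one critical point $\sG_*$. The main term of \eqref{odeG} strictly decreases $\mathcal L$ at every other shape.

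At $\sG_*$ we have $\sV=-(d_4/c_4)\sU$. Let $\pm u$ be the eigenvalues of $\sU$. Then $\varsigma=\varsigma_*$, and the ratio $\chi$ of the eigenvalues of $\sC$ is given by the first formula in \eqref{kstar}. So the main term of \eqref{odeR} equals $2/k_*$ at $\sG_*$.

\smallskip
\noindent\underline{Step 3: Conclusion.}
Let $\mathcal V=\{\mathcal L\le\mathcal L(\sG_*)+\delta_1\}$ with $\delta_1$ small. Take $\delta$ so small that $\Delta\mathcal L<0$ on the part of $\mathcal V$ where $\mathcal L\ge\mathcal L(\sG_*)+\delta_1/2$. Then $\sG'\in\mathcal V$. The ratio $\Delta\log R^2/\Delta s$ is close to $2/k_*$, and $(|\Delta\sG|+|\Delta\ell|)/\Delta s$ is as small as we wish. This gives (ii) and (iii). For $\ell=0$, the squares of the two singular values add up to $q_N$, so $p_N^2\le q_N/2$. Part (i) follows by continuity.

In (iv), $s_l\to\infty$, since otherwise $\gamma_l$ would be bounded below. So $R_l\to\infty$. If $|\ell_l|\ge\eps$ for a large $l$, then (iii) drives $\ell$ out of $[-\delta,\delta]$. Hence $\ell_l\to0$. Then $\sG_l\to\sG_*$ by \eqref{odeG}, and $s_l/\log R_l\to k_*$ by \eqref{odeR}. Finally $\Delta s\sim\gamma=e^{-(1+4/k_*+o(1))s}$, which gives $l=e^{(1+4/k_*+o(1))s_l}$.
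\end{proof}

\section{A priori estimates}\label{S5}

\subsection{The barrier and the bootstrap hypothesis}
For an admissible $N$, put
\[
\rho=(1+R^2y^2)^{1/2}\sim\lr z,\qquad E=e^{-0.99y^2/2},\qquad\eta=R^{-0.03},\qquad\phi=\min\{1,(\lambda e^{p^2/2})^{0.8}\}.
\]
With $\sigma=c_0/4$ and constants $\kappa,B,K$ specified below, define the invariant functions
\begin{gather*}
P=hR^{-4.9}\lr y^{-n},\qquad W=\eta hE+P,\qquad\hat G=h(R/\rho)^{2.05}E,\\
G_1=K\phi\,\one_{p\le Bb}\,\hat G,\qquad G_2=hR^{2.1}\rho^{-7}\lr y^{7-n},\qquad G_3=\lambda R^{-\sigma}e^{-\kappa q},\qquad G=G_1+G_2+G_3 .
\end{gather*}
The inner region is $\cT=\{p\le Bb\}\cup\{|z|\le R^{1/4}\}$, and the outer region $\cO$ is its complement. The function $W$ bounds the perturbation of the halo. The functions $G_1$, $G_2$, $G_3$ bound the edge of the loss cone, the avalanche, and the perturbation of the core.

The constants are chosen in the following order. The number $n_0$ depends only on $M$. We then fix any $n\ge n_0$ and $J\ge6$. Note that $\lambda\le R^{-6.5}$ and $b^2\sim\log R$. Next comes a constant $C_1=C_1(M,n)$, fixed in Lemma \ref{core}. We choose $\kappa\in(0,\sigma]$ so that $\kappa q\le\log R$ for $|z|\le C_1b$, and put $B=(10/\kappa)^{1/2}$. Then $K$ is taken large, then a radius $A$, and finally the initial size $R_0$ of the halo.

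The following comparisons are immediate from the definitions:
\begin{equation}\label{cmp}
\begin{gathered}
N\le C_M\hat G,\qquad P\le G_2,\qquad\hat G+G_2\ls R^7P,\qquad\hat G\ls R^{4.9}G_2,\qquad
\eta hE+P/\lr y=o(\hat G+P),\\
G_2\le12P\ \text{ if }y\ge1,\qquad G_2\gs hR^{0.35}\ \text{ if }|z|\le R^{1/4},\\
hR^{2.05}=o(G_2)\ \text{ if }|z|\le b^3,\qquad hR^{2.1}=o(G_3)\ \text{ if }|z|\le C_1b .
\end{gathered}
\end{equation}

\noindent\underline{The data.}
Let $N_0$ have size $R_0$, mass $R_0^{-J}$, shape $\sG_*$ and spin $\ell_0\in[-\delta/2,\delta/2]$. Let $\vartheta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. We empty the loss cone with the cutoff
\[
\Upsilon=1-\big(1-\vartheta(p^2-b^2)\big)\,\vartheta(|z|-b^3).
\]
It is smooth, because $p^2$ is smooth where $p<p_+$. We take
\begin{equation}\label{data}
F_0=M^0+\Upsilon N_0+f_0\ge0 .
\end{equation}
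Here $M^0$ is the Maxwellian with $\Psi(M^0)=\Psi(M)-\Psi(\Upsilon N_0)$, and $f_0$ is any continuous symmetric function with $\Psi(f_0)=0$ and $|f_0|\le\lambda_0^{10}\lr z^{-n}$. The local solution given by Lemma \ref{local} is symmetric, by uniqueness.

\smallskip
\noindent\underline{The two Maxwellians.}
At each time, the core $M_c$ is the symmetric Maxwellian near $M$ with
\begin{equation}\label{modc}
\int_{q\le1}(F-M_c)\varphi\,dz=0\quad\text{for all }\varphi .
\end{equation}
On the period $I_l$ the halo is a fixed Maxwellian $N=N_l$, and all quantities above refer to it. The next halo is defined by
\begin{equation}\label{modh}
\int_{p>Bb_l}(F-N_{l+1})\varphi\,dz=0\quad\text{at }t=(l+1)\pi,\quad\text{for all }\varphi .
\end{equation}
We put
\[
\Theta=\frac{|F-M_c|}{G}\ \text{ in }\cT,\qquad\Theta=\frac{|F-M_c-N|}{W}\ \text{ in }\cO .
\]
At $t=0$ the parameters of $M_c$ and $M^0$ differ by $O(h)$, and $f_0=o(P)$. By \eqref{cmp}, $\Theta(0)\le C_M/K+o(1)$. Moreover $\Theta(0)=o(1)$ in $\cO$ and on bounded sets.

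In the rest of this section we make the following assumption on an interval $[0,T)$.

\smallskip
\noindent\textbf{(H)} \emph{The solution exists, $M_c$ lies in a fixed small neighbourhood of $M$, the halos $N_l$ are defined and admissible, and $\Theta\le1$.}

\smallskip
If the last period is unfinished, quantities involving $F$ are integrated only up to $T$. Lower bounds on brackets refer to complete periods. We argue by induction on $l$, so Proposition \ref{flux} below is available for the periods before the current one.

By Lemma \ref{orbit}(iv), for $0\le k\le n-7$,
\begin{equation}\label{L1}
\int_\cT(G+N)\lr y^k\,dz\ls mb^2R^{-2},\qquad\int W\lr y^k\,dz\ls\eta m .
\end{equation}
Since $\Psi(F)=\Psi(M)$, it follows that $|\Psi(M_c)-\Psi(M)|\ls mR^2\le R^{-2.5}$. Hence $|\log(M_c/M)|\ls R^{-2.5}\lr z^2$. In particular
\begin{equation}\label{Mc}
M_c=(1+o(1))M\ \text{ if }q\le4b^2,\qquad M_c+M=o(G_3)\ \text{ if }q\ge4b^2 .
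\end{equation}

We decompose the solution as
\[
F=M_c+g+H,\qquad g=\one_\cT\frac{G_3}G(F-M_c),\qquad H=N+f .
\]
Then $|g|\le G_3$. We have $|H|\le G_1+G_2$ in $\cT$, and $|H|+N\ls\hat G+G_2$ everywhere. By \eqref{cmp} we can write $f=f_1+f_2$ with
\[
|f_1|\le12W,\quad|f_1-\one_\cO f|\le12P,\quad|f_2|\ls\Gamma E,\qquad
\Gamma:=h\Big(\frac{R^{2.05}}{\lr z^{2.05}}\one_{p\le Bb}+\frac{R^{2.1}}{\lr z^{7}}\Big).
\]
Let $\sK_Nf=2Q^+(N,f)-\nu(f)N$, and put
\begin{align*}
\cE&=\sK_Nf_2+Q^+(f,f),\\
\cC&=2Q^+(M_c+g,H)+2Q^+(M_c,g)+Q^+(g,g)-\nu(g+H)M_c-\sT M_c .
\end{align*}
Within a period we have the identities
\begin{align}
Q(H,H)&=-\nu(H)f+\sK_Nf_1+\cE,\label{eqH}\\
(\sT+\nu(F))(F-M_c)&=\nu(H)N+\sK_Nf_1+\cE+\cC,\label{eqT}\\
(\sT+\nu(F))(F-M_c-N)&=\sK_Nf_1+\cE+\cC-\nu(M_c+g)N .\label{eqO}
\end{align}

\subsection{Collisions within the halo}
Put $\dd_N=[\nu(N)]+\gamma$. By Lemma \ref{orbit}(ii),
\begin{equation}\label{dN}
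c_M\lambda\big(e^{-p_N^2/2}+R^{-2}\big)\le\dd_N\le C_M\lambda .
\end{equation}
In $\cT$, and for $|z|\ls R$, we have $p_N\ls1$ and so $[\nu(N)]\sim\lambda$.

\begin{lem}\label{halo}
We have
\begin{gather*}
[|\sK_Nf_1|]\le\Big(\frac{C_M}n+\frac C{\lr y}\Big)\dd_NW,\\
[\nu(|f|)]\le\Big(o(1)+\frac{Cb^2}{\lr z}\Big)\dd_N,\qquad
[|\cE|]\le\Big(o(1)+\frac{CR^{0.23}}{\lr z}\Big)\dd_NW .
\end{gather*}
\end{lem}

\begin{proof}
The first bound is Lemma \ref{ratio} after rescaling. Put $\varrho=e^{-0.989|x_N|^2/2}$. By Lemma \ref{orbit}(iii), for fixed $x$ the set $\{v:\ p\le Bb,\ \lr z\le\Lambda\}$ has volume $\ls b^2\Lambda^3\lr x^{-2}$. The integral of $|v-v'|^{-1}$ over a set is at most a constant times its volume to the power $2/3$. Summing over dyadic $\Lambda$, we get
\[
\cP\Gamma\ls hR^{2.1}\lr x^{-4/3},\qquad\int\Gamma E\lr y^{n+1}dv\ls hR^3b^2\lr x^{-2}\varrho .
\]
Also, the integral of $\Gamma$ over any plane in $v$ is $\ls hR^{2.1}$. Define
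\[
\psi_\Lambda=\lambda\lr y\Big\{\big(\eta+\Lambda\lr x^{-4/3}\big)\varrho+R^{-4.9}\lr{x_N}^{-4}\Big\}.
\]
Since $|v-v'|\ls R\lr y\lr{y'}$, we have $\nu(\Gamma E+W)\ls\psi_{b^2}$.

In \eqref{carleman} we have $E(v')E(v_*')=E(v)E(v_*)$, and $v_*=v'+v_*'-v$ runs over a plane for fixed $v'$. Therefore
\[
Q^+(\Gamma E,\,\Gamma E+hE)+\nu(\Gamma E)N\ls\lambda R^{0.2}\lr x^{-4/3}\varrho\,hE .
\]
Next, $Q^+(\eta hE,\eta hE)=\nu(\eta hE)\,\eta hE$. The rescaled forms of \eqref{g2} and \eqref{g3} give
\[
Q^+(\Gamma E+\eta hE,P)+Q^+(P,P)\ls\psi_{R^{0.1}}P .
\]
Altogether $|\cE|\ls\psi_{R^{0.23}}W$.

By Lemma \ref{orbit}(i),
\[
[\psi_\Lambda]\ls\Big(\eta+\frac\Lambda{\min\{\lr z,R\}}\Big)\lambda e^{-0.988p_N^2/2}+o(\gamma).
\]
For $|z|\le R$, the factor $\lambda e^{-0.988p_N^2/2}$ is $\ls\dd_N$. In general it is at most $\lambda(e^{-p_N^2/2}+R^{-2})^{0.988}\ls R^{0.024}\dd_N$, by \eqref{dN}. So $[\psi_\Lambda]\le(o(1)+C\Lambda/\lr z)\dd_N$ for $\Lambda\le R^{1/4}$, and the lemma follows.
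\end{proof}

\subsection{Collisions with the core}

\begin{lem}\label{core}
We have $|\cC|\le0.85\,\nu(M)G_2+\cC'$, where for some $c>0$
\begin{equation}\label{Cest}
\begin{aligned}
[\cC']\le{}&\Big(o(1)+\frac C{\lr z}\Big)[\nu(M)](G_2+G_3)+C\lambda R^{-\sigma}e^{-\kappa p^2/2}(\hat G+G_2+G_3)\\
&+C\,\one_{\{|z|\ge b^3,\,p\le2b\}}\,\lr p^{-c}\lambda^{0.8}e^{-0.1p^2}\hat G .
\end{aligned}
\end{equation}
For $p>Bb$,
\begin{equation}\label{far}
\big[\,|\cC|+|\sT M_c|+\nu(M_c+G_3)(N+|H|)+\nu(F)G_3\big]\le\lambda^3P .
\end{equation}
On bounded sets, with $L$ the linearized operator at $M$,
\begin{equation}\label{loc}
Q(F,F)=Lg+o(\lambda R^{-\sigma}),\qquad F-M_c=g+o(\lambda R^{-\sigma}).
\end{equation}
\end{lem}

\begin{proof}
Recall that $[\nu(M)]\gs e^{-(1-4\sigma)q/2}$ and $M_c\ls e^{-(1-o(1))q/2}$. By \eqref{Mc}, $M_c\le(1+o(1))M^\flat+G_3$, where $M^\flat=M\one_{q\le4b^2}$.

\smallskip
\noindent\underline{Step 1: The term $\nu(H)M_c$.}
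If $|x_q|\le b$, then all points $(x,v')$ have pericentre at most $|x_q|$ and lie in $\cT$. Hence, for all $x$,
\[
\nu(|H|)\ls\lambda\lr z\Big(\min\{1,(\lambda e^{|x_q|^2/2})^{0.8}\}+R^{-1.9}\Big)\ls\lambda R^{-6\sigma}\lr z\,e^{\sigma q/2}.
\]
As $\kappa\le\sigma$, this gives $\nu(|H|)M_c=o([\nu(M)]G_3)$.

\smallskip
\noindent\underline{Step 2: The term $\sT M_c$.}
Both $|H|$ and its integrals over planes are $\ls hR^{2.1}=\lambda R^{-1.9}$. With Step 1 and \eqref{carleman}, this gives \eqref{loc}. Differentiating \eqref{modc} gives $\int_{q\le1}(\sT M_c)\varphi=\int_{q\le1}Q(F,F)\varphi$. Since $\sT M_c\in M_c\sI$, we obtain
\begin{equation}\label{TMc}
|\sT M_c|\ls\lambda R^{-\sigma}\lr z^2M_c\ls\lr z^{-1}[\nu(M)]G_3 .
\end{equation}

\noindent\underline{Step 3: The terms containing $G_3$.}
Lemma \ref{ratio} gives $[2Q^+(M,G_3)+\nu(G_3)M]\ls\lr z^{-1}[\nu(M)]G_3$. We also have $Q^+(G_3,G_3)=\nu(G_3)G_3$. Apply \eqref{g2}, for the form $R^2q_N$, to the weights $G_2$ and $\rho^{-2.05}$. Using $E(v_*')\le E(v)/E(v')$, we get
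\[
Q^+(G_3,\hat G+G_2)\ls\lambda R^{-\sigma}\lr z\,e^{-0.9\kappa|x_q|^2}(\hat G+G_2).
\]
By Lemma \ref{orbit}(i), these terms are covered by the first line of \eqref{Cest}, and
\begin{equation}\label{nuG3}
[\nu(G_3)]\ls\lambda R^{-\sigma}e^{-\kappa p^2/2}.
\end{equation}

It remains to bound $2(1+o(1))Q^+(M^\flat,|H|)$. Here $|x_q|\le2b$ and $|v'|\ls b$. In particular $|H|\le G_1+G_2$ at all velocities.

\smallskip
\noindent\underline{Step 4: The avalanche.}
For $|z|\le C_1b$, \eqref{carleman} and \eqref{cmp} give $Q^+(M^\flat,G_2)\ls\nu(M)hR^{2.1}=o(\nu(M)G_3)$.

For $|z|\ge C_1b$, use \eqref{g1} for the form $R^2q_N$, whose coefficient $\beta$ we denote by $\tilde\beta$. Since $\rho^7G_2$ is non-increasing, $\Omega(\rho)\le\rho^2G_2/5$. Up to factors $1+O_n(1/C_1)$, we have $\Omega(\underline r)=\Omega(\rho)$, $\rho^2=\tilde\beta|v|^2$ and $\cP M^\flat=\nu(M^\flat)/|v|^2$. So
\[
2Q^+(M^\flat,G_2)\le\tfrac45\big(1+O_n(1/C_1)\big)\nu(M)G_2 .
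\]
We fix $C_1$ so that the coefficient is at most $0.84$.

\smallskip
\noindent\underline{Step 5: The edge of the loss cone.}
For $|z|\le b^3$, we have $Q^+(M^\flat,G_1)\ls\nu(M)hR^{2.05}=o(\nu(M)G_2)$.

Let $|z|\ge b^3$. The plane $\Sigma$ contains $v$, and $|v_*'|^2\ge|v|^2-|v'|^2$ on it. So the map $v_*'\mapsto w(x,v_*')$ sends $\Sigma$ to a plane $\Sigma'$ at a distance $D\sim|z|$ from the origin. On $\Sigma$ we have $\rho\sim|w|$ and $E(v_*')\ls E(v)$. By Lemma \ref{orbit}(iii), the pericentre at $(x,v_*')$ satisfies $p^2\le|x_q|^2-(x_q\cdot\hat w)^2$, where $\hat w=w/|w|$. Hence
\[
\phi(x,v_*')\le\lambda^{0.8}e^{0.4|x_q|^2}e^{-0.4(x_q\cdot\hat w)^2}.
\]
Let $\mathbf e$ be the unit normal of $\Sigma'$. Central projection and H\"older's inequality give
\[
\int_{\Sigma'}\frac{e^{-0.4(x_q\cdot\hat w)^2}}{|w|^{2.05}}\,dw
=D^{-0.05}\int_{\hat w\cdot\mathbf e>0}\frac{e^{-0.4(x_q\cdot\hat w)^2}}{(\hat w\cdot\mathbf e)^{0.95}}\,d\hat w\ls D^{-0.05}\lr x^{-c}.
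\]
Since $\cP M^\flat\ls e^{-|x_q|^2/2}/|z|$, we obtain
\[
Q^+(M^\flat,G_1)\ls|z|\,\lr x^{-c}\lambda^{0.8}e^{-0.1|x_q|^2}\hat G .
\]
Here $p\le2b$ and so $d\sim|z|$. Lemma \ref{orbit}(i) gives the last term of \eqref{Cest}.

\smallskip
Finally let $p>Bb$. The terms with $M^\flat$ vanish on such orbits, and $e^{-\kappa q/2}\le e^{-\kappa p^2/2}\le\lambda^{10}$. Moreover $\hat G+G_2\ls R^7P$ and $P\gs\lambda^3\lr z^{-n}$. So Steps 1--3 give \eqref{far}.
\end{proof}

\subsection{The loss cone and the collision frequency}

\begin{lem}\label{cone}
Fix $\Lambda\ge1$. Uniformly for $R/\Lambda\le|z|\le\Lambda R$,
\[
F=o(h)\ \text{ if }p^2\le b^2-\log b,\qquad F=N+o(h)\ \text{ if }p^2\ge b^2+\log b .
\]
\end{lem}

\begin{proof}
In this range $M_c$, $G_2$, $G_3$ and $W$ are $o(h)$. The first claim holds because $\phi\le b^{-0.4}$. The second is clear in $\cO$, so let $p\le Bb$.

Follow the orbit backwards for a time $\Lambda'/\lambda$, or until $t=0$. By Proposition \ref{ode}(ii), the relative change of the parameters of the halo during this time is $O(\Lambda'b^2R^{-2})$. So the jumps of $N$ add up to $o(h)$, and $b^2$ changes by $o(1)$. Since $d\sim|z|$, we have $[\nu(M)]\sim e^{-p^2/2}=o(\lambda)$. Also $\lambda^{0.8}e^{-0.1p^2}=o(\lambda)$. By Lemmas \ref{halo} and \ref{core}, the modulus of the right side of \eqref{eqO} has bracket $o(\lambda h)$. Moreover
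\[
[\nu(F)]\ge[\nu(N)]-[\nu(|f|)]-[\nu(G_3)]\gs\lambda .
\]
At the starting time $F-M_c-N$ is $O(h)$. If that time is $t=0$, it is $o(h)$. Hence $|F-M_c-N|\le(Ce^{-c\Lambda'}+o(1))h$, and $\Lambda'$ is arbitrary.
\end{proof}

In $\cT$ we measure the damping per period by
\[
\dd=[\nu(M)]+\lambda\ \text{ if }|z|\ge b^3,\qquad\dd=[\nu(M)]+\lambda b^{-8}\ \text{ if }|z|<b^3 .
\]
Note that $\dd\le C_M$ and $\gamma+\lambda R^{-\sigma}=o(\dd)$.

\begin{lem}\label{freq}
In $\cT$ we have $[\nu(F)]\ge c_M\dd$ and $[(\nu(M)-\nu(F))_+]=o(\dd)$. In $\cO$ we have $[|\nu(F)-\nu(N)|]=o(\dd_N)$.
\end{lem}

\begin{proof}
By \eqref{Mc},
\[
|\nu(F)-\nu(M)-\nu(N)|\le o(1)\nu(M)+2\nu(G_3)+\nu(|f|).
\]
For $|z|\ge b^3$ the claims follow from \eqref{nuG3} and Lemma \ref{halo}. For $|z|<b^3$ we use $F\ge0$ and distinguish two cases.

Suppose that $e^{-|x_q|^2/2}\ge\lambda b^{-7}$. Since $G\ls\lambda R^{-\sigma}$, we have $F=(1+o(1))M$ at all $(x,v')$ with $v_q'$ bounded. So $\nu(F)\ge(1-o(1))\nu(M)\gs\lambda b^{-7}$.

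Otherwise $|x_q|^2>b^2+14\log b$ and $\nu(M)\ls\lambda b^{-4}$. Consider the velocities $v'$ with $R\le|w'|\le2R$ and $|x_q\cdot\hat w'|\le1$. They satisfy $|v'|\sim R$ and fill a volume $\gs R^3b^{-3}$. By Lemma \ref{orbit}(iii), they have $p'^2\ge|x_q|^2-2$. So $F\gs h$ there, by Lemma \ref{cone}. Thus $\nu(F)\gs\lambda b^{-3}$, which is larger than $\nu(M)+\lambda b^{-8}$.
\end{proof}

\subsection{The evolution of the halo}

\begin{prop}\label{flux}
On $I_l$ we have $\int_{p>Bb}(F-N)\varphi\,dz=O(\gamma m)$. If $I_l\subset[0,T)$, then \eqref{modh} has a unique solution $N'=N_{l+1}$ near $N=N_l$, and it satisfies \eqref{step}. With primes denoting the quantities attached to $N'$,
\begin{equation}\label{update}
\cT\subset\cT',\qquad G'\ge(1-C\gamma)G,\qquad W'\ge(1+\gamma)W\ \text{ for }y\ge A,\qquad|N'-N|=o(\dd_N)W .
\end{equation}
\end{prop}

\begin{proof}
Recall that $\gamma m=\lambda hb^2R^4=\lambda^2b^2$. We first show that $\int_{p>Bb}(F-N)\varphi=o(\gamma m)$ at $t=l\pi$. For $l=0$ the integral is $O(\lambda^{10})$, by \eqref{data}. For $l\ge1$, \eqref{modh} reduces it to an integral over $Bb_{l-1}<p\le Bb_l$. On this set $|F-N|\ls\hat G+G_2$, and $0\le b_l^2-b_{l-1}^2\ls\gamma$. By Lemma \ref{orbit}(iv), the integral is $O(\gamma hR^4)=o(\gamma m)$.

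The time derivative of $\int_{p>Bb}(F-N)\varphi$ is $\int_{p>Bb}Q(F,F)\varphi$. By \eqref{far}, replacing $Q(F,F)$ by $Q(H,H)$ changes its time integral by $o(\gamma m)$. Since $\int Q(H,H)\varphi\,dv=0$, identity \eqref{eqH} gives
\[
\int_{p>Bb}Q(H,H)\varphi\,dz=\int_{p\le Bb}\big(\nu(N)f+\nu(f)f-\sK_Nf_1-\cE\big)\varphi\,dz .
\]
We integrate in time along orbits first. By Lemma \ref{halo} and \eqref{cmp},
\[
\big[\,|\nu(f)f|+|\sK_Nf_1|+|\cE|\,\big]\ls\lambda\Big\{\Big(o(1)+\frac{b^2}{\lr z}\Big)\hat G+b^2G_2+W\Big\}.
\]
By Lemma \ref{orbit}(iv), these three terms contribute $o(\gamma m)$.

For the first term, $[\nu(N)|f|]\ls\lambda(\hat G+G_2)$. So it contributes $O(\gamma m)$ over any part of the period, which proves the first assertion. The set where $|z|<R/\Lambda$ or $|z|>\Lambda R$ contributes at most $(C/\Lambda+o(1))\gamma m$. The shell $|p^2-b^2|\le\log b$ contributes $o(\gamma m)$. On the rest, $f=-N\one_{p\le b}+o(h)$ by Lemma \ref{cone}. As $\Lambda$ is arbitrary, at $t=(l+1)\pi$ the integral $\int_{p>Bb}(F-N)\varphi$ equals the right side of \eqref{step}.

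After rescaling by $m$ and $R$, the map $N'\mapsto(\int_{p>Bb}N'\varphi)_\varphi$ is $C^1$-close to the map $N'\mapsto(\int N'\varphi)_\varphi$. The inverse function theorem gives $N'$ and \eqref{step}.

We now use Proposition \ref{ode}(ii). The numbers $b$ and $R$ increase, so $\cT\subset\cT'$. The factors $E$, $\lr y^{7-n}$ and $\one_{p\le Bb}$ in $G$ increase, and the others are multiplied by $1+O(\gamma)$. For $y\ge1$, the two parts of $W$ are multiplied by at least
\[
(1-C_M\gamma)\,e^{c_M\gamma y^2/3}\qquad\text{and}\qquad(1-C_M\gamma)(1+c_M\gamma/2)^{n/2}.
\]
Both exceed $1+\gamma$ if $y\ge A$ and $n\ge n_0$, with $A$ and $n_0$ large.

Finally,
\[
|N'-N|\ls\gamma he^{-0.999y^2/2}\le\gamma\eta^{-1}e^{-0.0045y^2}W .
\]
If $y^2\ge7\log R$, this is $o(\gamma)W$. If $y^2\le7\log R$, then Proposition \ref{ode}(i) and \eqref{dN} give $\dd_N\gs\lambda R^{-1.82}$, while $\gamma/\eta=\lambda b^2R^{-1.97}$.
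\end{proof}

\section{Proof of Theorems \ref{T1}, \ref{T2} and \ref{T3}}\label{S6}

\subsection{The two bounded regions}

\begin{lem}\label{compact}
Assume (H). For each fixed $A$, we have $\Theta=o(1)$ on $\{|z|\le A\}$ and on $\cO\cap\{y\le A\}$.
\end{lem}

\begin{proof}
Take any sequence of solutions satisfying (H), and times $t_j$ at which $R\to\infty$. We apply Proposition \ref{relax} twice and omit the index $j$. If a time interval below reaches $t=0$, then the function $u$ considered satisfies $u(0)\to0$ on bounded sets. We then extend $u$ to negative times as a constant along orbits, with $S=-Lu$.

\smallskip
\noindent\underline{The halo.}
Freeze $N,R,h,\lambda,\eta$ and $\cO$ at their values at $t_j$. On $[t_j-\lambda^{-1}\log R,\,t_j]$ put
\[
u(t,z)=(\eta h)^{-1}\big(\one_\cO(F-M_c-N)\big)(t,Rz).
\]
The earlier outer regions contain $\cO$. On this interval, the relative change of the parameters of the halo is $O(b^2R^{-2}\log R)=o(\eta)$. So $|u|\ls\omega_n$. Along a subsequence, $h^{-1}N(t,Rz)$ converges to a Maxwellian $\cM$.

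By \eqref{eqO}, \eqref{far}, Lemma \ref{halo} and Lemma \ref{freq}, we have $\sT u=\lambda(Lu+S)$ in $R^{-1}\cO$. Here $L$ is linearized at $\cM$, and $[|S|]\to0$ on bounded sets. We have used that $|z|\ge R^{1/4}$ in $\cO$ and that $P=o(\eta h)$. By symmetry, the first assertion of Proposition \ref{flux}, and \eqref{L1}, we have $\Psi(u)\to0$. Proposition \ref{relax}, with $\epsilon=\lambda$, gives $u(t_j)\to0$ on bounded sets.

\smallskip
\noindent\underline{The core.}
Let $a$ be the value of $\lambda R^{-\sigma}$ at $t_j$. On $[t_j-\log R,\,t_j]$ put $u=a^{-1}\one_{|z|\le Z}(F-M_c)$. If $Z\to\infty$ slowly enough, then \eqref{loc} and \eqref{TMc} give
\[
|u|\le2e^{-\kappa q},\qquad\sT u=Lu+k+O(Z^{-9})\quad\text{for }|z|\le Z .
\]
Here $L$ is linearized at $M$, and $k(t)$ is bounded in $M\sI$.

Let $\Pi$ be the projection onto $M\sI$ that preserves $\Psi$. It commutes with $\sT$, and $\Pi L=L\Pi=0$. So $\sT\Pi u=k+o(1)$. Therefore $\one_{|z|\le Z}(u-\Pi u)$ satisfies the hypotheses of Proposition \ref{relax} with $\epsilon=1$, and it tends to zero on bounded sets at time $t_j$. Condition \eqref{modc} then forces $\Pi u(t_j)\to0$. Hence $u(t_j)\to0$ on bounded sets.
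\end{proof}

\subsection{Closing the bootstrap}

\begin{prop}\label{close}
If $n_0,K,A,R_0$ are large, then (H) implies $\Theta\le0.95$ on $[0,T]$.
\end{prop}

\begin{proof}
We also prove, by induction, that at the start of each period
\begin{equation}\label{ind}
\Theta\le0.9\ \text{ in }\cT,\qquad\Theta\le0.5\ \text{ in }\cO .
\end{equation}
This holds at $t=0$. By Lemma \ref{compact} and \eqref{update}, Steps 1 and 2 need only treat the orbits in $\cT$ with $|z|\ge A$ and the orbits in $\cO$ with $y\ge A$. Let $\eps>0$ be small, depending only on $M$.

\smallskip
\noindent\underline{Step 1: The inner region.}
We claim that the right side of \eqref{eqT} is bounded in modulus by $(0.85\,\nu(F)+\psi)G$, where $\psi\ge0$ and
\begin{equation}\label{psi}
[\psi]\le\Big(\frac{C_M}n+\frac{C_M}K+\frac CA+o(1)\Big)\dd\le\eps\dd .
\end{equation}
For $p\le Bb$ and $|z|\ge b^3$, the definition of $\phi$ and Lemma \ref{orbit}(ii) give
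\begin{equation}\label{key}
\big(\lambda+\lambda^{0.8}e^{-0.1p^2}\big)\hat G\le2\big(e^{-p^2/2}+\lambda\big)\phi\,\hat G\le\frac{C_M}K\,\dd\,G_1 .
\end{equation}

Consider first $\nu(H)N+\sK_Nf_1+\cE$, and use Lemma \ref{halo} and \eqref{cmp}. For $|z|\le R^{1/4}$, the bracket of its modulus is $\ls\lambda hR^{0.2}=o(\dd G_2)$. For $|z|>R^{1/4}$, it is at most $C_M\lambda\hat G+(C_M/n+o(1))\lambda P$. In that case we use \eqref{key} and $P\le G_2$.

Next consider $\cC$. By Lemma \ref{freq}, replacing $0.85\,\nu(M)$ by $0.85\,\nu(F)$ costs $o(\dd)$ in $[\psi]$. The first term of \eqref{Cest} is acceptable as it stands. The second is $o(\dd G)$. For its part containing $\hat G$, this follows from $\hat G=o(G_2)$ if $|z|<b^3$, from \eqref{key} if $|z|\ge b^3$ and $p\le Bb$, and from $\lambda^{10}\hat G=o(P)$ if $p>Bb$. By \eqref{key}, the third term is at most $C\lr p^{-c}\dd\,G_1$. This is an arbitrarily small multiple of $\dd G$ when $p$ is large. For bounded $p$, we have
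\[
G_1\ls\lambda^{0.8}\hat G\ls R^{-5.2+4.9}G_2 .
\]
So the third term is $o(\dd G)$, and \eqref{psi} is proved.

Along the orbit we thus have $\frac d{dt}\Theta\le-\nu(F)(\Theta-0.85)+\psi$. By \eqref{ind}, $\Theta\le0.9+\eps\dd\le0.95$ during the period. By Lemma \ref{freq}, at the end of the period
\[
\Theta\le0.85+0.05\,e^{-c_M\dd}+\eps\dd\le0.9-\eps\dd ,
\]
if $\eps$ is small. Replacing $G$ by $G'$ multiplies $\Theta$ by at most $1+C\gamma$. Since $\gamma=o(\dd)$, we recover $\Theta\le0.9$.

\smallskip
\noindent\underline{Step 2: The outer region.}
By \eqref{eqO}, \eqref{far} and Lemma \ref{halo}, $\frac d{dt}\Theta\le-\nu(F)\Theta+\psi$ with $[\psi]\le\eps\dd_N$. So $\Theta\le0.5+o(1)$ during the period. At its end, Lemma \ref{freq} and \eqref{update} give
\[
\frac{|F-M_c-N'|}{W'}\le\frac{\frac12e^{-[\nu(N)]}+(\eps+o(1))\dd_N}{1+\gamma}\le\frac12,
\]
because $\dd_N=[\nu(N)]+\gamma\to0$.

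\smallskip
\noindent\underline{Step 3: Orbits that change region.}
No orbit leaves $\cT$. Suppose that an orbit of $\cO$ belongs to $\cT'$. At the end of the period, $|F-M_c|\le N'+\frac12W'$ on it. Either $Bb<p\le Bb'$, so that $G_1'=K\hat G'$, or $|z|\le R'^{1/4}$, so that $h=o(G_2')$. In both cases \eqref{cmp} gives $|F-M_c|\le(\frac12+C_M/K+o(1))G'$. This completes the induction.
\end{proof}

\subsection{End of the proofs}

\noindent\underline{Step 1: Continuation.}
Let $[0,T)$ be the maximal interval on which (H) holds, and suppose that $T<\infty$. We allow $T=0$. We have $\lr z^7(N+W+G)=o(1)$. So $F\le D\rho^{-7}$ with $D$ depending only on $M$, and Lemma \ref{local} applies if $n_0$ is large. Thus $F$ extends beyond $T$. So does $M_c$, which is within $O(R^{-2.5})$ of $M$. If $T$ is a multiple of $\pi$, the new halo is admissible unless its spin exceeds $\delta$ in modulus.

Suppose that this exception does not occur. We know that $\Theta(T)\le0.95$. On any bounded set of $z$, continuity along orbits gives $\Theta\le0.96$ for a short further time. As $|z|\to\infty$ with $N$ fixed, both $G$ and $W$ are asymptotic to the same multiple of $\rho^{-n}$, and $M_c+N$ is negligible. So \eqref{tail}, with $Z$ large, gives $\Theta\le1$ for large $|z|$ as well. This contradicts the maximality of $T$.

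Therefore (H) holds for all time, unless $|\ell_l|>\delta$ for some $l$.

\smallskip
\noindent\underline{Step 2: Choice of the spin.}
Suppose that $M$ is non-rotating, $\ell_0=0$, and $f_0$ is unchanged by the three reflections. Then the same is true of $F$ and of every $N_l$, by uniqueness. So $\ell_l=0$ for all $l$, and the solution is global.

For general $M$, take $f_0=0$ and let $\ell_0$ vary in $[-\delta/2,\delta/2]$. Let $\mathcal U_\pm$ be the set of $\ell_0$ for which there is $l$ with $\pm\ell_l>\delta/4$ and $|\ell_j|<\delta$ for all $j\le l$. The set $\mathcal U_\pm$ contains $\pm\delta/2$. Both sets are relatively open, since each $N_l$ depends continuously on $\ell_0$ by Lemma \ref{local} and \eqref{modh}. They are disjoint, since by Proposition \ref{ode}(iii) the spin moves away from zero once $|\ell|>\delta/4$. An interval is connected, so some $\ell_0$ lies in neither set. The increments of $\ell$ are $O(\gamma)$, so for this $\ell_0$ we have $|\ell_l|\le\delta/4$ for all $l$. Again the solution is global.

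\smallskip
\noindent\underline{Step 3: Asymptotics.}
For these global solutions, Proposition \ref{ode}(iv) gives the behaviour of $R$ and $m$. Hypothesis (H) and \eqref{L1} give \eqref{profile}. By conservation, $\Psi(M)-\Psi(M_c)=\Psi(N)+o(mR^2)$. Hence
\[
\int\lr z^k|M_c-M|\,dz\sim mR^2\to0 .
\]
This proves Theorem \ref{T2}.

For $k<2$, the term $M_c-M$ dominates $F-M$ in the weighted norm. For $k\ge2$ the norm of $F-M$ is $\ls mR^k$, and the region $|z|\ge R$ gives the matching lower bound. So $\int\lr z^k|F-M|\,dz\sim mR^{\max\{k,2\}}$, which is \eqref{rate}.

\smallskip
\noindent\underline{Step 4: Size of the data.}
Each Schwartz seminorm of $\Upsilon N_0$ is at most $CR_0^{j-J}$, where $j$ depends only on the seminorm. The same then holds for $M^0-M(0)$. Given a neighbourhood of $M(0)$, choose $J$ and then $R_0$ large. The datum \eqref{data} with $f_0=0$ is positive and lies in that neighbourhood. This proves Theorem \ref{T1}.

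In the non-rotating case, the data \eqref{data} with $\ell_0=0$, with $f_0$ reflection-symmetric and with $\|f_0\|_{X_n}<\lambda_0^{10}$ form a relatively open set. Take $J>n$. The union of these sets over all large $R_0$ has $M(0)$ in its closure. This proves Theorem \ref{T3}. \qed

\section{Appendix}

We use the notation of Section \ref{S2}, with $q$ in a compact set of forms.

\begin{lem}\label{local}
Given $D>0$, there is $n_2$ such that the following holds for $n\ge n_2$. If $F_0$ is continuous and $0\le F_0\le\min\{D\omega_7,D'\omega_n\}$, then \eqref{BE} has a unique solution of class $X_n$ on an interval $[0,T]$, where $T=T(n,D,D')>0$. It conserves $\Psi$, and it depends continuously on $F_0$ in $X_{n-1}$. For every $Z$,
\begin{equation}\label{tail}
\sup_{t\le T,\ r\ge Z}\frac F{\omega_n}\le\sup_{r\ge Z}\frac{F_0}{\omega_n}+\frac1{100}\sup_{t\le T,\ r\ge Z/2}\frac F{\omega_n}.
\end{equation}
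The same holds from any initial time.
\end{lem}

\begin{proof}
We have $[\lr z\lr x^{-4}]\ls1$. By \eqref{g3}, if $n$ is large and then $T$ is small, we have along every orbit
\begin{equation}\label{small}
\int_0^TQ_<^+(2D\omega_7,\omega_j)\,dt\le\frac{\omega_j}{200},\qquad j=n-1,\ n .
\end{equation}
Define $F^0=0$ and $(\sT+\nu(F^i))F^{i+1}=2Q_<^+(F^i,F^i)$, with datum $F_0$. By \eqref{small}, the bounds $0\le F^i\le\min\{2D\omega_7,2D'\omega_n\}$ imply $0\le F^{i+1}\le2D'\omega_n$. They also imply $F^{i+1}\le2D\omega_7$ for small $T$, because $Q^+(\omega_n,\omega_n)\ls_n\omega_{n-1}$.

Let $u=F^i-F^{i-1}$ and $\|u\|=\sup|u|/\omega_{n-1}$. The source in the equation for $F^{i+1}-F^i$ is
\[
Q_<^+(F^i+F^{i-1},u)+Q_<^+(u,F^i+F^{i-1})-\nu(u)F^i .
\]
By \eqref{small}, the first term contributes at most $\|u\|/100$ to $\|F^{i+1}-F^i\|$. The other two are bounded by $C_nD'\|u\|\omega_{n-1}$. So the scheme contracts for small $T$.

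Any solution of class $X_n$ satisfies $F\le2D\omega_7$ for a short time, so the same estimate gives uniqueness and continuous dependence. The decay in $z$ justifies the conservation laws. Finally, \eqref{tail} follows from \eqref{small}, because $r(x,v_*')\ge r/\sqrt2$ in $Q_<^+$.
\end{proof}

\begin{lem}\label{moments}
Under the law \eqref{law}, $\xi_1$ and $\xi_2$ are independent, and
\[
\mathbb E\xi_1^2=\tfrac12,\qquad\mathbb E\xi_1^4=\tfrac34,\qquad\mathbb E\xi_2^2=\mu,\qquad\mathbb E\xi_2^4=\tfrac72\mu .
\]
\end{lem}

\begin{proof}
Only the last two identities need proof. Up to a constant, $\int e^{-a\xi_2^2/2}\nu_0(\xi_2)\,d\xi_2$ equals $a^{-1/2}$ times the mean length of a centred Gaussian vector with covariance $\mathrm{diag}(1+1/a,1,1)$. In polar coordinates, this is proportional to
\[
I(a)=\frac1a\int_0^1\sqrt{a+s^2}\,ds .
\]
Put $l_0=\log(1+\sqrt2)$. The integrals over $[0,1]$ of $(1+s^2)^{1/2}$, $(1+s^2)^{-1/2}$ and $(1+s^2)^{-3/2}$ are $(\sqrt2+l_0)/2$, $l_0$ and $1/\sqrt2$. Hence
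\[
I(1)=\frac{\sqrt2+l_0}2,\qquad-2I'(1)=\sqrt2,\qquad4I''(1)=\frac72\sqrt2 .
\]
Since $\mathbb E\xi_2^2=-2I'(1)/I(1)$ and $\mathbb E\xi_2^4=4I''(1)/I(1)$, the lemma follows.
\end{proof}

\end{document}
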